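\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ques}{Question}
\newcommand{\m}{\mathbf{m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rig}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\begin{document}
\title{Every sequence is orthogonal to almost every IET}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an arbitrary bounded sequence has a power saving in its correlation with every orbit of almost every interval exchange transformation (IET). The exponent depends only on the permutation, and the exceptional IETs have positive Hausdorff codimension. This removes all stationarity from Chaika's disjointness theorem and makes it quantitative. In particular, every orbit of a typical IET equidistributes along any prescribed set with $N^{1-\kappa}$ elements up to $N$. We also treat weighted multiple averages at every point, and show that the threshold for orthogonality in short intervals is polylogarithmic. The key step is to use about $\log N$ rigidity times at once.
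\end{abstract}

\begin{defn}
Let $\Delta=\{L\in\mathbb{R}^d: l_i>0,\ \sum l_i=1\}$ and let $\pi$ be a permutation of $d\ge2$ letters. Cut $[0,1)$ into consecutive half-open intervals of lengths $l_1,\dots,l_d$, and translate them so that the $j$th lands in position $\pi(j)$. The resulting bijection $T=T_{L,\pi}$ is an \emph{interval exchange transformation}.
\end{defn}

We fix an irreducible $\pi$ and identify $T$ with $L$. Normalized Lebesgue measure on $\Delta$ is denoted by $\m$. The set of $L$ with rationally independent coordinates is $\Delta'$; its complement has dimension $d-2$. Let $\B$ be the set of $f\colon[0,1)\to\mathbb{C}$ with integral $0$ and total variation at most $1$. These functions satisfy $|f|\le1$.

\begin{defn}
A sequence $a\colon\mathbb{N}\to\mathbb{C}$ is \emph{orthogonal} to $T$ if $\sum_{n\le N}a(n)f(T^nx)=o(N)$ for all $f\in\B$ and all $x\in[0,1)$.
\end{defn}

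Chaika \cite{C} proved that each ergodic transformation is disjoint from almost every IET. Consequently a bounded sequence that is generic for an ergodic measure is orthogonal to almost every IET. Our main theorem assumes nothing about the sequence, and it gives a rate.

\begin{thm}\label{main}
There is $\kappa>0$, depending only on $\pi$, with the following property. Let $a\colon\mathbb{N}\to\mathbb{C}$ be any sequence. For every $T$ outside a subset of $\Delta$ of Hausdorff dimension at most $d-1-\kappa$, there is $C=C(a,T)$ such that
$$\Big|\sum_{n=1}^N a(n)f(T^nx)\Big|\le C N^{\frac12-\kappa}\Big(\sum_{n=1}^N|a(n)|^2\Big)^{\frac12}$$
for all $N\ge1$, all $f\in\B$ and all $x\in[0,1)$.
\end{thm}

For bounded $a$ the right side is $O(N^{1-\kappa})$. This applies, for example, to the M\"obius function. Chaika's theorem is recovered in Section \ref{end}. We also obtain two corollaries.

\begin{cor}\label{sets}
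Let $A\subset\mathbb{N}$, put $A_N=A\cap[1,N]$, and assume $|A_N|\ge N^{1-\kappa}$ for large $N$. For every $T$ outside a set of dimension at most $d-1-\kappa$, the discrepancy of $(T^nx)_{n\in A_N}$ is $O(N^{-\kappa/2})$, uniformly in $x$.
\end{cor}

Only the size of $A$ matters. The primes qualify, and so does $\{\lfloor n^c\rfloor\}$ for $c>1$ close to $1$, and so does any set of comparable size with no structure at all.

\begin{cor}\label{prod}
Let $S$ be any IET, on any number of intervals, and let $U\subset[0,1)$ be a half-open interval. For every $T$ outside a set of dimension at most $d-1-\kappa$,
$$\sup_{f\in\B}\ \sup_{x,y}\Big|\sum_{n=0}^{N-1}f(T^nx)1_U(S^ny)\Big|=O(N^{1-\kappa}).$$
\end{cor}

This is a quantitative form of the unique ergodicity of products \cite[Corollary 1]{C}.

The method also handles several orbits at once. Write $a_D(u)=\frac1D\sum_{t=1}^D a(u+t)$. A product of orbits need not have mean zero, so we now ask the weight to have small local means.

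\begin{thm}\label{multi}
Let $a$ be bounded, with $\lim_{D\to\infty}\limsup_{N\to\infty}\frac1N\sum_{u\le N}|a_D(u)|=0$. Almost every $T$ has the following property. For all $r$, all positive integers $p_1,\dots,p_r$ and all $f_1,\dots,f_r$ of bounded variation,
$$\frac1N\sum_{n=1}^N a(n)f_1(T^{p_1n}x_1)\cdots f_r(T^{p_rn}x_r)\to0$$
uniformly in $x_1,\dots,x_r$.
\end{thm}

Next we let the starting point change from one short window to another. For $|a|\le1$ put
$$\Gamma_T(N,W)=\frac1{NW}\sum_{u=0}^{N-1}\ \sup_{f\in\B,\ x}\Big|\sum_{n=1}^W a(u+n)f(T^nx)\Big|.$$

\begin{thm}\label{short}
There are $\tau_1,\tau_2>0$, depending only on $\pi$, such that:
\begin{enumerate}
\item For every sequence with $|a|\le1$ and almost every $T$, the maximum of $\Gamma_T(N,W)$ over $(\log N)^{\tau_1}\le W\le N$ tends to $0$.
\item There is a sequence $a$ with values $\pm1$ such that every $T\in\Delta$ satisfies $\limsup_N\Gamma_T(N,\lfloor(\log N)^{\tau_2}\rfloor)\ge\frac18$.
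\end{enumerate}
\end{thm}

Thus a single sequence can correlate with \emph{every} IET on windows of slowly growing length. Arguments by disjointness work with windows of fixed length, which is why a quantitative approach is needed for general sequences.

The positive statements all come from one inequality at a single scale.

\begin{thm}\label{key}
Fix $r\ge1$. There are $\kappa_0,c\in(0,\frac12]$ and $C$, depending only on $\pi$ and $r$, with the following property. Let $a\colon\Z\to\mathbb{C}$ vanish outside $N$ consecutive integers, and put $D=\lfloor N^c\rfloor$. There is a set $E(a)\subset\Delta'$ with $\m(E(a))\le CN^{-\kappa_0}$ such that every $T\in\Delta'\setminus E(a)$ satisfies
\begin{align}
\Big|\sum_t a(t)f(T^tx)\Big|&\le CN^{\frac12-\kappa_0}\|a\|_2,\label{one}\\
\Big|\sum_t a(t)\prod_{i=1}^r f_i(T^{p_it}x_i)\Big|&\le CN^{\frac12-\kappa_0}\|a\|_2+CN^{\frac12}\|a_D\|_2.\label{many}
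\end{align}
Here $f\in\B$, the points $x,x_i$ are arbitrary, $1\le p_i\le r$, and the $f_i$ have supremum norm and total variation at most $1$.
\end{thm}

The idea is as follows. A typical IET has about $\log N$ times $q_k\le N$ at which it is nearly periodic. Differencing an orbit along several of these times gains a small factor for each of them. So the Fourier transform of every orbit is concentrated, up to a power of $N$, on frequencies $\theta$ for which most of the $q_k\theta$ are near integers. On the other hand, a fixed $\theta$ that is not too close to $0$ has this property only for a polynomially small set of IETs.

The closest earlier work is \cite{C}. It plays the rigidity times of Veech \cite{V3} against a fixed spectral measure, one time at a time, and we take this strategy from it. Power savings were known for $a\equiv1$ by Zorich \cite{Z}. For $a(n)=e^{2\pi in\theta}$ they are due to Avila, Forni and Safaee \cite{AFS} outside the rotation classes, following \cite{F,BS} for flows. Those bounds are locally uniform in $\theta$, which ours are not. Orthogonality to the M\"obius function, without a rate, was proved for almost every $3$-IET in \cite{CE}. For almost every IET it is due to Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR}, who combine \cite{C} with a version of the Matom\"aki--Radziwi\l\l\ theorem. The quantity $\Gamma_T$ is modeled on the strong MOMO property of \cite{EKLR}. Following the vector of return times modulo $\Z^d$ goes back to Veech \cite{V3}. Weighting it by a negative power of its distance to $\Z^d$ is an idea of Avila and Forni \cite{AF}, and we use it through a drift inequality in the style of \cite{EM}.

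Section 1 collects facts about Rauzy--Veech induction. Section 2 proves the two estimates on rigidity times described above. Section 3 combines them to prove Theorem \ref{key}. Section 4 deduces Theorems \ref{main}, \ref{multi} and \ref{short}. The last section proves the corollaries and says what the method does not reach.

\section{Rauzy--Veech induction}

Every $L\in\Delta'$ determines an infinite path in the Rauzy diagram, starting at $\pi$. A finite path $\gamma$ has a nonnegative integer matrix $M(\gamma)$ of determinant $\pm1$. The \emph{cylinder} $\Delta_\gamma$ consists of the length vectors whose path begins with $\gamma$. It is the simplex spanned by the normalized columns of $M(\gamma)$. Let $h(\gamma)$ be the vector of column sums and $H(\gamma)$ its largest entry. We call $h$ \emph{$\nu$ balanced} if $\max h_j\le\nu\min h_j$. We use the following standard facts (see \cite{V1,V2} and \cite[Sections 1 and 2]{C}).

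\begin{itemize}
\item[(R1)] Let $L\in\Delta_\gamma$ and $L'=M(\gamma)^{-1}L$. The first return map of $T$ to $[0,\sum l'_j)$ is an IET with lengths $L'$. Its $j$th interval $I_j$ has return time $h_j(\gamma)$. The sets $T^tI_j$, $0\le t<h_j(\gamma)$, are intervals, called the \emph{floors} of the $j$th \emph{tower}. The floors of all the towers partition $[0,1)$. So each orbit is a succession of \emph{passes} through towers.
\item[(R2)] We have $M(\gamma\xi)=M(\gamma)M(\xi)$. All passes through the $j$th tower of $\gamma\xi$ consist of the same sequence of passes through towers of $\gamma$. The $i$th tower occurs $M(\xi)_{ij}$ times in this sequence.
\item[(R3)] We have $\m(\Delta_\gamma)=\prod_j h_j(\gamma)^{-1}$. Conditioned on $\Delta_\gamma$, the normalization of $L'$ has density proportional to $\langle h(\gamma),\cdot\rangle^{-d}$. If $h(\gamma)$ is $\nu$ balanced, this density lies between $\nu^{-d}$ and $\nu^d$.
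\item[(R4)] One step of induction increases $\sum h_j$ and at most doubles $H$. The Rauzy diagram is strongly connected, and some loop $\gamma_*$ at $\pi$ has a positive matrix.
\end{itemize}

We also need \cite[Corollary 1.7]{K}, in the form given in \cite[Section 2]{C}.

\begin{prop}[Kerckhoff]\label{ker}
There are $\rho>0$ and $K_0,\nu_0>1$ such that, for every path $\gamma$, a proportion at least $\rho$ of $\Delta_\gamma$ follows an extension $\gamma'$ of $\gamma$ with $h(\gamma')$ $\nu_0$ balanced and $H(\gamma')\le K_0H(\gamma)$.
\end{prop}

Fix $\gamma_*$, and let $\nu\ge2$ bound the entries of $M(\gamma_*)$.

\begin{defn}
A \emph{block} is a path from $\pi$ that ends with $\gamma_*$ and has no shorter initial segment ending with $\gamma_*$.
\end{defn}

The matrix $A$ of a nonempty concatenation of blocks has $M(\gamma_*)$ as a right factor. Hence
\begin{equation}\label{cols}
1\le A_{ij}\le\nu A_{ij'}\quad\text{for all } i,j,j'.
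\end{equation}
After $k\ge0$ blocks, the heights are therefore $\nu$ balanced and at least $2^k$. By (R3), given the first $k$ blocks, the law of the remaining path lies between $\nu^{-d}$ and $\nu^d$ times the law of the whole path. We call this \emph{bounded distortion}.

The next lemma is well known; sharper estimates are in \cite{AGY}.

\begin{lem}\label{tail}
Almost every path is an infinite concatenation of blocks. There are $s_0>0$ and $C_0$ such that the concatenation $\gamma_k$ of the first $k$ blocks satisfies $\int H(\gamma_k)^{s_0}\,d\m\le C_0^k$.
\end{lem}

\begin{proof}
For each vertex of the diagram, fix a path from it that ends with $\gamma_*$. Given $\gamma$, wait for the first extension provided by Proposition \ref{ker}. By (R3), the chosen path is then followed with probability bounded below. So there are $\rho_1>0$ and $K_1$ such that a proportion at least $\rho_1$ of $\Delta_\gamma$ follows an extension that ends with $\gamma_*$ and has $H\le K_1H(\gamma)$.

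This event is decided by the first step at which $H>K_1H(\gamma)$, and at that step $H\le2K_1H(\gamma)$. Iterating from the empty path, the probability that there is no first block with $H\le(2K_1)^j$ is at most $(1-\rho_1)^j$. This gives the moment bound for $k=1$. The general case follows from bounded distortion, because $H$ is submultiplicative.
\end{proof}

\begin{lem}\label{avg}
Let $\gamma$ be a concatenation of blocks, possibly empty. Let $|g|\le1$ be constant on each floor of the towers of $\gamma$. After $k$ further blocks, the average of $g$ along a pass through any tower is within $2(1-\nu^{-2})^k$ of $\int g$.
\end{lem}

\begin{proof}
Suppose one block with matrix $A$ changes the heights from $h$ to $h'$. The new $j$th average is the convex combination of the old ones with weights $A_{ij}h_i/h'_j$. By \eqref{cols}, the weights for two values of $j$ differ by a factor of at most $\nu^2$. So the diameter of the set of $d$ averages is multiplied by at most $1-\nu^{-2}$. Finally, $\int g$ is always a convex combination of these averages.
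\end{proof}

\begin{lem}\label{step}
Let $f$ have total variation at most $1$. Let $f_\gamma$ equal, on each floor of the towers of $\gamma$, the mean of $f$ on that floor. Then the sum of $|f-f_\gamma|$ over any $N$ consecutive points of an orbit is at most $N/\min_jh_j(\gamma)+2$.
\end{lem}

\begin{proof}
The orbit segment meets at most that many passes. The floors visited in one pass are disjoint intervals, so the oscillations of $f$ on them sum to at most $1$.
\end{proof}

\section{Many rigidity times at once}

Write $e(t)=e^{2\pi it}$. For a number or vector $y$, let $\|y\|$ be its distance to the integer lattice in the maximum norm. For a vector $w$, let $|w|$ be its maximum norm.

Our first lemma says that, for a fixed frequency $\theta$, the vector $\theta h$ is repelled from $\Z^d$. If $\theta\notin\Z$ then $\theta h(\gamma)\notin\Z^d$, because $M(\gamma)$ is unimodular. So we may define $V(\gamma)=\|\theta h(\gamma)\|^{-s}\ge1$, where $s=\min(\frac12,s_0/d)$.

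\begin{lem}\label{drift}
There are $K\ge2$ and $\ell_0$ such that, for all $\theta\notin\Z$, all $k\ge0$ and all positive multiples $\ell$ of $\ell_0$,
$$\E\big[V(\gamma_{k+\ell})\mid\gamma_k\big]\le\tfrac12V(\gamma_k)+K.$$
\end{lem}

\begin{proof}
Let $y\in\mathbb{R}^d\setminus\Z^d$, and choose $w\in y+\Z^d$ with $|w|=\|y\|$. Put $A=M(\gamma_\ell)$ and $H=H(\gamma_\ell)$, and let $A^*$ be the transpose of $A$. We bound $\|A^*y\|$ from below in two cases.

Suppose $|A^*w|\le\frac12$, so that $\|A^*y\|=|A^*w|$. The entries of $L'=A^{-1}L$ are positive and sum to at most $2^{-\ell}$. Since $\langle L,w\rangle=\langle L',A^*w\rangle$, we get
$$\|A^*y\|\ge2^\ell|\langle L,w\rangle|.$$

Suppose instead that $|A^*w|>\frac12$. Then $\|y\|>1/(2H)$. By Cramer's rule the integer matrix $A^{-1}$ has entries of size at most $H^{d-1}$. Hence
$$\|A^*y\|\ge\frac{\|y\|}{dH^{d-1}}\ge\frac1{2dH^d}.$$

The affine function $L\mapsto\langle L,w\rangle$ has supremum norm $|w|$ on $\Delta$. Either its oscillation is at least $|w|/2$, or its modulus is everywhere at least $|w|/2$. In both cases $\m\{|\langle L,w\rangle|<t|w|\}\le C_dt$ for all $t>0$. As $s\le\frac12$ and $ds\le s_0$, Lemma \ref{tail} now gives
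$$\int\|A^*y\|^{-s}\,d\m\le C'_d2^{-\ell s}\|y\|^{-s}+2dC_0^\ell.$$

Choose $\ell_0$ with $\nu^dC'_d2^{-\ell_0s}\le\frac12$, and take $y=\theta h(\gamma_k)$. Bounded distortion gives the inequality for $\ell=\ell_0$, with some additive constant $K'$. Iteration gives it for all multiples of $\ell_0$, with constant $2K'$.
\end{proof}

It is important that $K$ does not depend on $\ell$. We now fix $r$ and choose constants in the following order. Put
$$\delta=(4K)^{-1/s},\qquad\beta=\delta^{-2},\qquad b=\tfrac14\nu^{-d},\qquad\Lambda=32r^2\nu^2.$$
Choose $\epsilon\in(0,\frac12)$ so small that $\eta=2\Lambda\beta\epsilon$ satisfies
\begin{equation}\label{eta}
\eta\le1\quad\text{and}\quad3d\nu^d\eta\le\frac{b\log(4/3)}{4\log(1+K)}.
\end{equation}
Put $\omega=\epsilon^{d-1}$. Finally, choose a multiple $\ell\ge2$ of $\ell_0$ with
\begin{equation}\label{ell}
2(1-\nu^{-2})^\ell\le\epsilon\,(1-2^{-1/(d-1)}).
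\end{equation}

\begin{defn}
\emph{Stage $k$} is the path $\gamma_{k\ell}$. Its heights are $h^{(k)}$, and the largest of them is $H_k$. Stage $k$ is \emph{$j$-rigid} if, in every column of the matrix leading from stage $k$ to stage $k+1$, the $j$th entry is at least $1-\epsilon$ times the column sum. Such a $j$ is unique, and we put $q_k=h^{(k)}_j$. The set of rigid stages in $[n,2n)$ is $\Rig_n$.
\end{defn}

Since $\ell\ge2$, the matrices between stages have all entries at least $2$. Thus $H_{k+1}\ge2H_k$, and
\begin{equation}\label{sumH}
\sum_{k'<k}H_{k'}\le H_k.
\end{equation}

\begin{lem}\label{prob}
For each $j$, given stage $k$, the probability that this stage is $j$-rigid lies between $\frac12\nu^{-d}\omega$ and $\nu^d\omega$.
\end{lem}

\begin{proof}
We have $\m\{l_j\ge1-t\}=t^{d-1}$. If stage $0$ is $j$-rigid then $l_j\ge1-\epsilon$, because $L$ is a convex combination of the normalized columns. Conversely, apply Lemma \ref{avg} to the indicator function of the $j$th interval of $T$. By \eqref{ell}, stage $0$ is $j$-rigid for almost every $L$ with $l_j\ge1-2^{-1/(d-1)}\epsilon$. So for $k=0$ the probability lies in $[\omega/2,\omega]$. Bounded distortion gives the general case.
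\end{proof}

The rigidity times are packaged into the weight
$$Z_n(\theta)=\prod_{k\in\Rig_n}\frac{1+\eta}{1+\beta|1-e(q_k\theta)|^2}.$$
It depends only on the path up to stage $2n$, and it is small unless most $q_k\theta$ are near integers. The next two propositions say that every orbit lives where $Z_n$ is not small, while at a fixed frequency $Z_n$ is usually very small. We write $\hat F(\theta)=\sum_tF(t)e(-t\theta)$.

\begin{prop}\label{det}
Suppose the path of $T$ reaches stage $2n$. Let $g_1,\dots,g_r$ be bounded by $1$ and constant on the floors of stage $n$. Let $1\le p_i\le r$, let $x_1,\dots,x_r$ be any points, and put
$$G(t)=\prod_{i=1}^rg_i(T^{p_it}x_i).$$
If $F$ is the restriction of $G$ to an interval of $N\ge H_{2n}$ integers, extended by zero, then
$$\int_0^1\frac{|\hat F(\theta)|^2}{Z_n(\theta)}\,d\theta\le N+2(1+4\beta)^nH_{2n}.$$
\end{prop}

\begin{prop}\label{rand}
There are $c_1>0$ and $C$ such that, for all $n$ and all $\theta\notin\Z$,
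$$\int Z_n(\theta)\,d\m\le C\|\theta\|^{-s}e^{-c_1n}.$$
\end{prop}

Proposition \ref{det} rests on the following lemma. For $k\in\Rig_n$ put $\partial_kG(t)=G(t+q_k)-G(t)$. For $J\subset\Rig_n$ put $\partial_J=\prod_{k\in J}\partial_k$.

\begin{lem}\label{diff}
Let $G$ be as in Proposition \ref{det}. If $J\subset\Rig_n$ has largest element $k$, and $P$ is an interval of at least $H_{k+1}$ integers, then
$$\sum_{t\in P}|\partial_JG(t)|\le(\Lambda\epsilon)^{|J|}|P|.$$
\end{lem}

\begin{proof}
We use induction on $|J|$. For empty $J$ the inequality holds on every interval. Write $J=J'\cup\{k\}$, where stage $k$ is $j$-rigid. Call a pass through a tower of stage $k$ a \emph{defect} if that tower is not the $j$th.

Fix $t$. Suppose that, for each $i$, no defect of the orbit of $x_i$ meets the time interval $[p_it,\,p_i(t+2H_k)]$. All passes through the $j$th tower have length $q_k$, and they read the same values of $g_i$ because $k\ge n$. So $u\mapsto g_i(T^ux_i)$ is $q_k$-periodic on that interval. Hence $\partial_kG$ vanishes on $[t,t+H_k]$. By \eqref{sumH}, $\partial_JG(t)=\partial_{J'}\partial_kG(t)=0$.

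A defect lasts at most $H_k$ steps. So the values of $t$ for which a given defect violates this supposition lie in an interval $P'$ of $4H_k$ integers. Applying the inductive hypothesis to $P'$ and to $P'+q_k$ gives
\begin{equation}\label{local}
\sum_{t\in P'}|\partial_JG(t)|\le8H_k(\Lambda\epsilon)^{|J|-1}.
\end{equation}

It remains to count the defects that matter for $t\in P$. For each $i$ they meet a time interval of at most $r(|P|+2H_k)\le2r|P|$ integers. Passes of stage $k+1$ have length at least $H_{k+1}/\nu$. So this time interval meets at most
$$\frac{2r\nu|P|}{H_{k+1}}+2\le\frac{4r\nu|P|}{H_{k+1}}$$
of them. Each consists of at most $\nu H_{k+1}/H_k$ passes of stage $k$. By (R2) and rigidity, a proportion at most $\epsilon$ of these are defects. Summing over $i$, at most $4r^2\nu^2\epsilon|P|/H_k$ defects matter. Multiplying by \eqref{local} completes the induction.
\end{proof}

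\begin{proof}[Proof of Proposition \ref{det}]
Let $P$ be the given interval and let $J\subset\Rig_n$. By \eqref{sumH}, $\partial_JF(t)=1_P(t)\,\partial_JG(t)$ for all but at most $2H_{2n}$ values of $t$. Both $\partial_JF$ and $\partial_JG$ are bounded by $2^{|J|}$. Parseval's identity and Lemma \ref{diff} give
$$\int_0^1|\hat F(\theta)|^2\prod_{k\in J}|1-e(q_k\theta)|^2\,d\theta=\|\partial_JF\|_2^2\le(2\Lambda\epsilon)^{|J|}N+2\cdot4^{|J|}H_{2n}.$$
Multiply by $\beta^{|J|}$ and sum over $J$. Since $2\Lambda\beta\epsilon=\eta$, we obtain
$$\int_0^1|\hat F(\theta)|^2\prod_{k\in\Rig_n}\big(1+\beta|1-e(q_k\theta)|^2\big)\,d\theta\le(1+\eta)^{|\Rig_n|}N+2(1+4\beta)^nH_{2n}.$$
Now divide by $(1+\eta)^{|\Rig_n|}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rand}]
Put $V_k=\|\theta h^{(k)}\|^{-s}$. Let
$$\varphi_k=\frac{1+\eta}{1+\beta|1-e(q_k\theta)|^2}$$
if stage $k$ is rigid, and $\varphi_k=1$ otherwise. Both $\varphi_k$ and $V_{k+1}$ are determined by stage $k+1$. Write $\E_k$ for expectation conditioned on stage $k$. Put
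$$\alpha=\frac{b\omega}{4\log(1+K)}\le\frac12,\qquad c_1=\frac\alpha2\log\frac43.$$
Then $2c_1\le b\omega/4$, and \eqref{eta} says that $3d\nu^d\eta\omega\le2c_1$. We claim that
\begin{equation}\label{super}
\E_k[\varphi_kV_{k+1}^\alpha]\le e^{-c_1}V_k^\alpha.
\end{equation}
By the inequalities of Cauchy--Schwarz and Jensen, the left side is at most
$$(\E_k\varphi_k^2)^{1/2}(\E_kV_{k+1})^\alpha.$$
We always have $\varphi_k^2\le1+3\eta$, and $\varphi_k=1$ unless the stage is rigid. So Lemma \ref{prob} gives $\E_k\varphi_k^2\le1+2c_1$.

If $V_k\ge4K$, Lemma \ref{drift} gives $\E_kV_{k+1}\le\frac34V_k$. The left side of \eqref{super} is then at most $e^{c_1}(3/4)^\alpha V_k^\alpha=e^{-c_1}V_k^\alpha$.

If $V_k<4K$, there is a $j$ with $\|\theta h_j^{(k)}\|>\delta$. Should the stage be $j$-rigid, then $|1-e(q_k\theta)|^2\ge16\delta^2$, and so $\varphi_k^2\le(2/17)^2<\frac12$. By Lemma \ref{prob} this improves our bound to
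$$\E_k\varphi_k^2\le1+2c_1-b\omega.$$
Also $\E_kV_{k+1}\le(1+K)V_k$, since $V_k\ge1$. The left side of \eqref{super} is then at most
$$\exp\big(c_1-\tfrac12b\omega+\tfrac14b\omega\big)V_k^\alpha\le e^{-c_1}V_k^\alpha.$$
This proves the claim.

Apply \eqref{super} for $k=2n-1,\dots,n$, and recall that $V_{2n}\ge1$. We get
$$\int Z_n(\theta)\,d\m\le e^{-c_1n}\int V_n^\alpha\,d\m\le e^{-c_1n}\int V_n\,d\m.$$
By Lemma \ref{drift} the last integral is at most $V_0+2K$, and $V_0=\|\theta\|^{-s}$.
\end{proof}

\section{Proof of Theorem \ref{key}}

In this section constants depend only on $\pi$ and $r$. Put $n(N)=\lfloor c_0\log N\rfloor$, where $c_0>0$ is so small that
$$(1+4\beta)^{n(N)}\le N^{1/2}\quad\text{and}\quad C_0^{2\ell n(N)}\le N^{s_0/4}.$$
Let $\G_N$ be the set of $L\in\Delta'$ whose path reaches stage $2n(N)$ and has $H_{2n(N)}\le N^{1/2}$. By Lemma \ref{tail} and Markov's inequality,
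\begin{equation}\label{good}
\m(\Delta\setminus\G_N)\le N^{-s_0/4}.
\end{equation}

Frequencies near $0$ will be handled by the following weak form of the deviation bound of \cite{Z}.

\begin{lem}\label{dev}
There are $c_2>0$ and $C$ such that $|\sum_{t=1}^Nf(T^tx)|\le CN^{1-c_2}$ for all $T\in\G_N$, all $f\in\B$ and all $x$.
\end{lem}

\begin{proof}
Let $n=n(N)$. Replace $f$ by its means on the floors of stage $n$. This preserves the integral, and by Lemma \ref{step} it changes the sum by at most $2^{-n}N+2$. By Lemma \ref{avg}, the complete passes of stage $2n$ contribute at most $2(1-\nu^{-2})^nN$. The incomplete passes contribute at most $2N^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $c=\min(\frac12,c_0c_1/3)$, $D=\lfloor N^c\rfloor$ and $n=n(N)$. Let $\Theta$ be the set of $\theta\in\mathbb{R}/\Z$ with $\|\theta\|\le1/(2D)$. Define
$$Y=\int_{\theta\notin\Theta}Z_n(\theta)\,|\hat a(-\theta)|^2\,d\theta.$$
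Proposition \ref{rand} gives
$$\int Y\,d\m\le CDe^{-c_1n}\|a\|_2^2\le C'N^{-2c}\|a\|_2^2.$$
Let $E(a)$ consist of those $L\in\Delta'$ that lie outside $\G_N\cap\G_D$, together with those $L\in\G_N$ for which $Y>N^{-c}\|a\|_2^2$. By \eqref{good} and Markov's inequality, $\m(E(a))$ is bounded by a constant times a negative power of $N$.

Fix $T\in\Delta'\setminus E(a)$. Let $P$ be an interval of $N$ integers supporting $a$, and put
$$\Phi(t)=1_P(t)\prod_{i=1}^rf_i(T^{p_it}x_i).$$
The sum in \eqref{one} is the case $f_1=f$, $p_1=1$, $f_2=\dots=f_r=1$. In all cases
$$\sum_ta(t)\Phi(t)=\int_0^1\hat a(-\theta)\hat\Phi(\theta)\,d\theta.$$

We first consider $\theta\notin\Theta$. Let $F$ be obtained from $\Phi$ by replacing each $f_i$ by its means on the floors of stage $n$. We have $|\Phi-F|\le2$. Applying Lemma \ref{step} to $r$ orbit segments of length $rN$ gives
$$\|\Phi-F\|_2^2\le2r\,(r2^{-n}N+2).$$
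Since $T\in\G_N$, Proposition \ref{det} gives $\int|\hat F|^2/Z_n\le3N$. By Cauchy--Schwarz,
\begin{equation}\label{high}
\Big|\int_{\theta\notin\Theta}\hat a(-\theta)\hat\Phi(\theta)\,d\theta\Big|\le\|a\|_2\|\Phi-F\|_2+(3NY)^{1/2}.
\end{equation}
The right side is at most $CN^{1/2-\kappa_0}\|a\|_2$ for a suitable $\kappa_0>0$.

Now consider $\theta\in\Theta$. There the Fourier multiplier of the moving average of length $D$ has modulus at least $2/\pi$. Hence every finitely supported sequence $v$ satisfies
\begin{equation}\label{low}
\int_\Theta|\hat v|^2\le\frac{\pi^2}4\|v_D\|_2^2.
\end{equation}
Using \eqref{low} for $v=a$, and $\|\Phi\|_2^2\le N$, we bound the integral over $\Theta$ by $\frac\pi2N^{1/2}\|a_D\|_2$. With \eqref{high}, this proves \eqref{many}.

For \eqref{one}, use \eqref{low} for $v=\Phi$ instead. Since $T\in\G_D$, Lemma \ref{dev} gives $|\Phi_D(u)|\le CD^{-c_2}$ whenever $(u,u+D]\subset P$. At most $2D$ other values of $\Phi_D$ are nonzero, and they are bounded by $1$. So
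$$\|\Phi_D\|_2^2\le CND^{-2c_2}+2D.$$
The integral over $\Theta$ is at most $\frac\pi2\|a\|_2\|\Phi_D\|_2$. This proves \eqref{one} after decreasing $\kappa_0$.
\end{proof}

\begin{rem}\label{cyl}
Stop the path of $L\in\Delta'$ at the first step where $H>N$. Whether $L\in E(a)$ depends only on this stopped path, and it depends on $a$ in a Borel way. By (R4), $E(a)$ is therefore the intersection of $\Delta'$ with a union of cylinders that have disjoint interiors and satisfy $H\le2N$.
\end{rem}

\section{Proofs of Theorems \ref{main}, \ref{multi} and \ref{short}}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r=1$ in Theorem \ref{key}. For $j\ge1$ put $u_j=\lceil2^{j(1-\kappa_0/2)}\rceil$. For each multiple $N'$ of $u_j$ in $[1,2^{j+1}]$, apply Theorem \ref{key} to $a1_{[1,N']}$, with $2^{j+1}$ in the role of $N$. Let $E_j$ be the union of the resulting exceptional sets. Then
$$\m(E_j)\le C2^{-j\kappa_0/2}.$$

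Let $T\in\Delta'\setminus E_j$ and $2^j\le N<2^{j+1}$. Let $N'$ be the largest multiple of $u_j$ not exceeding $N$. Bound the sum up to $N'$ by \eqref{one}, and the remaining terms by Cauchy--Schwarz. This gives
$$\Big|\sum_{n=1}^Na(n)f(T^nx)\Big|\le\big(CN^{\frac12-\kappa_0}+u_j^{1/2}\big)\|a1_{[1,N]}\|_2\le C'N^{\frac12-\frac{\kappa_0}4}\|a1_{[1,N]}\|_2.$$
So the inequality of the theorem holds, for any $\kappa\le\kappa_0/4$, on $\Delta'\setminus\limsup E_j$. The finitely many remaining values of $N$ are absorbed into $C(a,T)$.

It remains to bound the dimension of $\limsup E_j$. By Remark \ref{cyl} and (R3), $E_j$ is made of simplices with disjoint interiors, each of measure at least $2^{-d(j+2)}$. The inradius of a convex subset of $\Delta$ is at least a constant times its volume. So each of these simplices contains a ball of radius $\rho_j=c_32^{-dj}$, for some $c_3>0$.

If a convex set contains a ball of radius $\rho_j$, then its $\rho_j$-neighborhood lies in a translate of its double. Thus $E_j$ can be covered by $C\m(E_j)\rho_j^{-(d-1)}$ balls of radius $\rho_j$. The series $\sum_j\m(E_j)\rho_j^{-t}$ converges for $t<\kappa_0/(2d)$. Hence $\limsup E_j$ has dimension at most $d-1-\kappa_0/(2d)$, and we may take $\kappa=\kappa_0/(2d)$.
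\end{proof}

\begin{rem}\label{back}
Theorem \ref{key} allows weights supported on negative integers. So the same proof gives Theorem \ref{main} with $T^{-n}$ in place of $T^n$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{multi}]
We may assume $|a|\le1$. After adding constant factors and rescaling the $f_i$, it suffices to treat one $r$ at a time, with $p_i\le r$ and the $f_i$ as in Theorem \ref{key}.

Define $E_j$ as in the previous proof, using the constants for this $r$. Almost every $T$ lies in only finitely many $E_j$. By \eqref{many}, it is enough to show that $\|(a1_{[1,N']})_D\|_2^2=o(2^j)$ uniformly in $N'\le2^{j+1}$, where $D=\lfloor2^{(j+1)c}\rfloor$. This quantity is at most
$$2D+\sum_{0\le u<2^{j+1}}|a_D(u)|.$$
Fix $D_0$, and split each window of length $D$ into windows of length $D_0$ and a remainder. The sum above is then at most
$$\sum_{0\le u<2^{j+2}}|a_{D_0}(u)|+\frac{2^{j+1}D_0}D.$$
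Divide by $2^j$, let $j\to\infty$, and then let $D_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
(1) Take $r=1$ and put $W_j=\lceil j^{2/\kappa_0}\rceil$. Apply \eqref{one} to each window of $a$ of length $W_j$, and use the trivial bound on its exceptional set. This bounds $\Gamma_T(2^j,W_j)$ by a measurable function of $T$ whose integral is $O(W_j^{-\kappa_0})=O(j^{-2})$. So $\Gamma_T(2^j,W_j)\to0$ for almost every $T$.

Given $N$, choose $j$ with $2^{j-1}<2N\le2^j$. For $W\le N$, split each window of length $W$ into windows of length $W_j$ and a remainder. This gives
$$\Gamma_T(N,W)\le4\Gamma_T(2^j,W_j)+\frac{W_j}W.$$
So $\tau_1=3/\kappa_0$ works.

(2) Let $f=1_{[0,1/2)}-\frac12\in\B$. Let $\mathcal{W}_k$ be the set of words $(2f(T^n0))_{1\le n\le2^{k+1}}$, as $T$ ranges over $\Delta$. We first count these words.

Each $T^n0$ equals $\langle v,L\rangle$ for some $v\in\Z^d$ with $|v|\le n$. Recall that $\sum l_i=1$. The position of $T^n0$ relative to $\frac12$ and to the discontinuities is therefore decided by signs of integer linear forms in $L$ with coefficients at most $2n+1$. By induction on $n$, the word is determined by the signs of $O(2^{dk})$ linear forms that do not depend on $T$. Now $M$ linear forms on $\mathbb{R}^d$ produce $O(M^d)$ sign patterns, so $|\mathcal{W}_k|=O(2^{d^2k})$.

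List the elements of $\mathcal{W}_1$, then those of $\mathcal{W}_2$, and so on, as $w_1,w_2,\dots$. There is $C_1\ge1$ such that $w_i\in\mathcal{W}_k$ implies $k\le i\le2^{C_1k}$. Put $a(1)=1$, and fill $(4^{i-1},4^i]$ by repeating $w_i$ periodically. Let $\tau_2=1/(2C_1)$.

Fix any $T$ and a large $k$, and let $w_i\in\mathcal{W}_k$ be the word of $T$. Put $N=4^i$. Then $W=\lfloor(\log N)^{\tau_2}\rfloor\le2^k$. For at least $N/4$ values of $u<N$, the window $(u,u+W]$ lies within one copy of $w_i$. On such a window $a(u+n)=2f(T^nx)$ for some $x$ in the orbit of $0$, so the corresponding sum equals $W/2$. Hence $\Gamma_T(N,W)\ge\frac18$.
\end{proof}

\section{Concluding remarks}\label{end}

We begin with the corollaries.

\begin{proof}[Proof of Corollary \ref{sets}]
Apply Theorem \ref{main} to $a=1_A$. For an interval $U$ we have $\frac12(1_U-|U|)\in\B$. So the discrepancy is at most $2CN^{1/2-\kappa}|A_N|^{-1/2}\le2CN^{-\kappa/2}$.
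\end{proof}

\begin{proof}[Proof of Corollary \ref{prod}]
Let $X\subset[0,1)$ be the finite set of left endpoints of the intervals of $S$, together with the endpoints of $U$ that lie in $[0,1)$. Apply Theorem \ref{main} and Remark \ref{back} to the sequences $1_U(S^nz)$ and $1_U(S^{-n}z)$, for $z\in X$. Let $T$ avoid these finitely many exceptional sets.

Given $y$ and $N$, let $y'=S^{-k}z$ be the largest point of $\bigcup_{0\le n<N}S^{-n}X$ that is at most $y$. By induction on $n<N$, the map $S^n$ is a translation on $[y',y]$, and $S^n((y',y])$ misses $X$. So $1_U(S^ny)=1_U(S^ny')$ for $0\le n<N$. The sum to be estimated therefore equals
$$\sum_{t=-k}^{N-1-k}1_U(S^tz)f(T^t(T^kx)).$$
The terms with $t>0$ and the terms with $t<0$ each contribute $O(N^{1-\kappa})$.
\end{proof}

Here is how Theorem \ref{main} contains the main theorem of \cite{C}. Let $(\Omega,\mu,S)$ be a probability preserving system on a Lebesgue space, not necessarily ergodic. Let $g$ range over a countable dense family of bounded functions in $L^2(\mu)$, and apply the theorem to $a(n)=g(S^ny)$. By Remark \ref{cyl} and Fubini's theorem, almost every $T$ has the following property. For $\mu$-almost every $y$,
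$$\sum_{n\le N}g(S^ny)f(T^nx)=O(N^{1-\kappa})\quad\text{for all } x \text{ and all } f\in\B.$$
Divide by $N$ and integrate against a joining of $T$ and $S$. By bounded convergence, $f\otimes g$ has integral $0$. So the joining is the product measure.

The method has clear limits. Our $\kappa$ is very small, because strongly rigid stages are rare. In particular Corollary \ref{sets} does not reach the squares. The exceptional set necessarily depends on $a$, so we learn nothing about weights that are themselves produced by $T$. Veech's questions on the factors and self-joinings of a typical IET, recalled at the end of \cite{C}, are of that kind and are not addressed here.

\begin{ques}
What is the best saving in the inequality of Theorem \ref{main} for almost every $T$? Can it be expressed through growth rates of twisted Birkhoff sums?
\end{ques}

\begin{ques}
Let $A$ be any set with $|A_N|\ge N^c$ for some $c>0$ and all large $N$. Does every orbit of almost every IET equidistribute along $A$?
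\end{ques}

\begin{ques}
Is there a single critical exponent in Theorem \ref{short}, and if so, what is it?
\end{ques}

\end{document}
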